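# The exact asymptotic minimax risk of log-concave density estimation

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the minimax risk for estimating a log-concave density converges after normalization, and we identify the limit. This is done for $L_1$ loss in every dimension and for squared Hellinger loss on the line. At every log-concave density, with no smoothness assumption, the local minimax constant is an explicit affine invariant of the density times a universal number, which is defined by a Gaussian convex regression problem. Maximizing the invariant gives the global constant. On the line, the least favourable densities are proportional to $\cos^4$ for $L_1$ loss and to $\cos^{3/2}$ for squared Hellinger loss. In higher dimensions a spherically symmetric density is least favourable. Finally, we show that the univariate log-concave maximum likelihood estimator, although rate optimal, is not asymptotically minimax in squared Hellinger loss.

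## 1 Introduction

A density on $\mathbb R^d$ is log-concave if it has the form $f=e^{-\psi}$ with $\psi:\mathbb R^d\to(-\infty,\infty]$ convex. We call $\psi$ the potential of $f$ and write $\mathcal F_d$ for the class of upper semicontinuous log-concave densities. Suppose that $X_1,\dots,X_n$ are independent with density $f\in\mathcal F_d$. The minimax risk over $\mathcal G\subset\mathcal F_d$ is

$$
R_n(\mathcal G)=\inf_{\hat f}\sup_{f\in\mathcal G}\mathbb E\,\ell_p(\hat f,f),\qquad \ell_p(g,f)=\int|g^{1/p}-f^{1/p}|^p .
$$

The infimum runs over all nonnegative, possibly randomized, estimators. The loss $\ell_1$ is twice the total variation distance, and $\ell_2$ is the squared Hellinger distance. Both are affine invariant.

Much is known about the order of $R_n(\mathcal F_d)$. For $d=1$ and $p=2$ it is $n^{-4/5}$, and the maximum likelihood estimator (MLE) attains this order (Doss and Wellner, 2016; Kim and Samworth, 2016). For $d=1$ and $p=1$ it is $n^{-2/5}$ (see Devroye and Lugosi, 2001). For $d\ge2$ and $p=1$, Diakonikolas et al. (2017) conjectured the order $n^{-2/(d+4)}$. Kur et al. (2019) proved this up to a factor $(\log n)^{d(d+1)/(d+4)}$. Faster rates hold at densities with piecewise affine potential (Kim et al., 2018). In convex regression, Guntuboyina and Sen (2015) gave local minimax lower bounds near curved functions.

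These results leave open whether the normalized risk converges, which densities are hardest to estimate, and whether the MLE is optimal to first order. For smoothness classes, the theory of exact constants goes back to Pinsker (1980). It includes the work of Donoho and Johnstone (1998) on Besov bodies and of Korostelev and Nussbaum (1999) on the supremum norm. For shape-constrained densities under an integrated loss we know of no such result. Even for decreasing densities, the classical bounds of Birgé differ by a factor of ten (see Samworth, 2025, Section 2).

We answer the three questions for log-concave densities. As in the quantization theorem of Zador (1982), the limit is an explicit functional of the density times a universal number that comes from a limit over large cubes. As a by-product, the logarithmic factor in the bound of Kur et al. (2019) is removed.

Section 2 collects facts on log-concave densities. Section 3 introduces the universal constant and outlines an estimator that attains it. The main results are stated in Section 4 and illustrated in Section 5. Section 6 concerns the MLE, and Section 7 concludes. The proofs are in the appendix.

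## 2 Log-concave densities

For $f=e^{-\psi}\in\mathcal F_d$ let $U(f)$ be the interior of $\{f>0\}$. On $U(f)$ the distributional Hessian $D^2\psi$ is a measure with values in the positive semidefinite matrices. We write $\nabla^2\psi$ for the density of its absolutely continuous part. Put

$$B(f_0,\delta)=\{f\in\mathcal F_d:\|f-f_0\|_1<\delta\}.$$

We denote Lebesgue measure by $|\cdot|$, the Frobenius norm by $\|\cdot\|$ and the empirical measure by $\mathbb P_n$. The loss integrated over a set $S$ only is $\ell_p(g,f;S)$.

We use three standard facts. For the first two see Cule and Samworth (2010) and Kim and Samworth (2016). The third is due to Bronshtein (1976).

**(F1)** If $f_k\to f_0$ in $L_1$ within $\mathcal F_d$, the potentials converge locally uniformly on $U(f_0)$. Hence, on a compact subset of $U(f_0)$ and for small $\delta$, the potentials of members of $B(f_0,\delta)$ are uniformly close to $\psi_0$ and uniformly Lipschitz.

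**(F2)** Let $\mathcal K$ be the set of $f\in\mathcal F_d$ with mean of length at most 1 and covariance between $I/2$ and $2I$. It is compact in $L_1$ and has an envelope $e^{a'-a|x|}$ with $a>0$. Every sufficiently small ball $B(f_0,\delta)$ also has such an envelope.

**(F3)** A uniformly bounded and uniformly Lipschitz class of convex functions on a cube in $\mathbb R^d$ has $t$-nets in supremum norm of log-cardinality at most $Ct^{-d/2}$. The same bound holds for the convex subsets of the unit cube in $\mathbb R^{d+1}$, with the volume of the symmetric difference as distance.

**The maximum likelihood estimator.** For $d=1$ and $n\ge2$, the MLE $\hat f_n=e^{-\hat\psi_n}$ has a potential that is piecewise affine on the convex hull of the data. Its points of change of slope are called knots. Dümbgen and Rufibach (2009, Theorem 2.2) show that $\mathbb P_n\Delta\le\int\Delta\hat f_n$ whenever $\hat\psi_n-t\Delta$ is convex for some $t>0$. Applied to the negative of a tent function, this gives

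$$
\mathbb P_n\Delta\ \ge\ \int\Delta\hat f_n\qquad\text{if }\Delta(y)=(w-|y-\tau|)_+,\ w>0,\text{ and $\tau$ is a knot.}\tag{1}
$$

Kim and Samworth (2016) prove that

$$
\sup_{f\in\mathcal F_1}\mathbb E\,\ell_2(\hat f_n,f)\le Cn^{-4/5}.\tag{2}
$$

## 3 A Gaussian benchmark and a new estimator

For a positive definite matrix $A$ put $q_A(x)=x^\top Ax/2$. For an open parallelepiped $D$ let

$$\mathcal V(D,A)=\{v:\mathbb R^d\to\mathbb R\ :\ v=0\text{ outside }D,\ q_A+v\text{ is convex}\}.$$

Let $r(D,A,b)$ be the minimax risk over $\mathcal V(D,A)$, for the loss $\int_D|\hat v-v|^p$, when one observes

$$
dY=v\,dx+b^{-1/2}\,dW\quad\text{on }D,\tag{3}
$$

where $dW$ is standard white noise. Our universal constant is

$$
\kappa=\kappa_{d,p}=\sup_D\frac{r(D,I,1)}{|D|}=\lim_{L\to\infty}\frac{r(Q_L,I,1)}{L^d},\qquad Q_L=(-L/2,L/2)^d .
$$

The second equality is proved in Lemma A.2. Thus $\kappa$ is the minimax risk per unit volume for a convex function whose average Hessian is the identity.

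The estimator that attains $\kappa$ works as follows.

1. A small part of the sample gives a log-concave pilot estimate.
2. We find a block size, a large but bounded multiple of $n^{-1/(d+4)}$, at which the pilot potential is nearly quadratic on most blocks.
3. On each such block the remaining data are reduced to an experiment close to (3), and a minimax rule is applied.
4. The result is truncated to a narrow band around the pilot.

Only the convexity of the pilot is used in step 2, so the true density need not be smooth.

## 4 Main results

We assume throughout that one of the following holds.

- **C1:** $p=1$ and $d\ge1$.
- **C2:** $p=2$ and $d=1$.

Put $\alpha=p/(d+4)$ and

$$
\Omega(f)=\int_{U(f)}f^{1-2\alpha}\,(\det\nabla^2\psi)^{\alpha}.
$$

A change of variables shows that $\Omega$ is invariant under invertible affine maps. It is related to, but differs from, the functional affine surface areas of Caglar et al. (2016).

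**Theorem 4.1.** *We have $0<\kappa<\infty$. For every $f_0\in\mathcal F_d$, the quantity $\Omega(f_0)$ is finite and*

$$
\lim_{\delta\downarrow0}\liminf_{n\to\infty}n^{2\alpha}R_n(B(f_0,\delta))
=\lim_{\delta\downarrow0}\limsup_{n\to\infty}n^{2\alpha}R_n(B(f_0,\delta))
=p^{-p}\kappa\,\Omega(f_0).
$$

**Theorem 4.2.** *We have*

$$
\lim_{n\to\infty}n^{2\alpha}R_n(\mathcal F_d)=p^{-p}\kappa\max_{f\in\mathcal F_d}\Omega(f).
$$

*The maximum is attained at a spherically symmetric density. For $d=1$ the maximizers are exactly the affine images of*

$$f_*(x)=c_\gamma^{-1}\cos^\gamma x,\quad |x|\le\pi/2,\qquad \gamma=\frac{1-\alpha}{\alpha},\quad c_\gamma=\int_{-\pi/2}^{\pi/2}\cos^\gamma x\,dx,$$

*and $\Omega(f_*)=\frac{\gamma}{\gamma-1}(\gamma c_\gamma^2)^\alpha$.*

Inserting $\gamma=4$ and $\gamma=3/2$ gives the following.

**Corollary 4.3.** *As $n\to\infty$,*

$$
\begin{aligned}
\inf_{\hat f}\sup_{f\in\mathcal F_1}\mathbb E\int|\hat f-f|&\sim\kappa_{1,1}\Big(\frac{64\pi^2}{27}\Big)^{1/5}n^{-2/5},\\
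\inf_{\hat f}\sup_{f\in\mathcal F_1}\mathbb E\int(\hat f^{1/2}-f^{1/2})^2&\sim\frac{3\kappa_{1,2}}4\Big(\frac{3\pi\,\Gamma(5/4)^2}{2\,\Gamma(7/4)^2}\Big)^{2/5}n^{-4/5}.
\end{aligned}
$$

Theorem 4.1 is proved in Appendices B and C, and Theorem 4.2 in Appendix D.

## 5 Illustration of the constants

Ratios of local minimax constants do not involve $\kappa$ and are therefore explicit. On the line, $\Omega$ equals $(2\pi)^\alpha(1-2\alpha)^{-1/2}$ for normal densities and $2^\alpha\Gamma(1-\alpha)^2/\Gamma(2-2\alpha)$ for logistic densities.

| Density | $\Omega$, $L_1$ loss | $\Omega$, squared Hellinger loss |
|---|---|---|
| Least favourable | 1.879 | 5.516 |
| Normal | 1.864 | 4.664 |
| Logistic | 1.743 | 3.187 |
| Uniform, exponential, Laplace | 0 | 0 |

In $L_1$ loss, an arbitrarily small neighbourhood of the normal density is thus within one percent of being as hard as all of $\mathcal F_1$.

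Elementary bounds in Appendix A give $0.185\le\kappa_{1,1}\le0.709$ and $\kappa_{1,2}\ge0.109$. Hence the first constant in Corollary 4.3 lies between 0.34 and 1.34, and the second is at least 0.15.

## 6 Performance of the maximum likelihood estimator

By (2), the univariate MLE has the optimal rate. It misses the optimal constant by at least a fixed factor wherever that constant is positive.

**Theorem 6.1.** *Let $d=1$ and $p=2$. There is an absolute constant $c>0$ such that, for every $f_0\in\mathcal F_1$ and every $\delta>0$,*

$$
\liminf_{n\to\infty}\ n^{4/5}\sup_{f\in B(f_0,\delta)}\mathbb E\,\ell_2(\hat f_n,f)\ \ge\ (1+c)\,\frac{\kappa_{1,2}}4\,\Omega(f_0).
$$

*In particular, taking $f_0=f_*$,*

$$
\liminf_{n\to\infty}\ \frac{\sup_{f\in\mathcal F_1}\mathbb E\,\ell_2(\hat f_n,f)}{R_n(\mathcal F_1)}\ \ge\ 1+c .
$$

The reason lies in (1), which ties the fitted distribution to the empirical one at every knot. A knot can only occur where the empirical process permits it. As a result, a fixed share of the true curvature lies away from the knots, and rounding off the corners of $\hat\psi_n$ lowers the risk to first order. The proof is in Appendix E.

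## 7 Conclusions

The first-order difficulty of log-concave density estimation is governed by the single invariant $\Omega$. This determines the local and global minimax constants and the least favourable univariate densities. It also provides a benchmark that the univariate MLE does not reach.

Three points remain open. We have no closed form for $\kappa_{d,p}$. For $d\ge2$ we have not identified the radial profile of a least favourable density. Finally, our estimator searches over large nets and is not meant for computation.

# Appendix

## A Additional details on the Gaussian benchmark

Let $D$ be an open parallelepiped, $S\subset D$ a measurable set and $b>0$. Let $\mathcal W$ be a class of bounded functions on $D$ that is totally bounded in supremum norm. Denote by $\mathcal E_0(b)$ the experiment (3) with $v\in\mathcal W$. For $0<s\le1$ denote by $\mathcal E_s(b)$ the observation of a Poisson process on $D$ with intensity $bs^{-2}e^{-sv}$. The loss is $\int_S|\hat v-v|^p$.

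The class $\mathcal V(D,A)$ is an admissible choice of $\mathcal W$. Indeed, each partial derivative of $q_A+v$ is monotone along the corresponding coordinate lines and agrees with that of $q_A$ outside $\bar D$. The class is therefore uniformly Lipschitz.

**Lemma A.1.** *In each $\mathcal E_s(b)$ the minimax risk is the supremum of the Bayes risks of finitely supported priors. As $s\downarrow0$, each such Bayes risk converges to its value in $\mathcal E_0(b)$, and so does the minimax risk.*

*Proof.* Estimators may be truncated at $\pm\sup_{\mathcal W}\|v\|_\infty$. The Hellinger distance between the laws under $v$ and $v'$ is at most $C\|v-v'\|_\infty$, uniformly in $s\in[0,1]$. Risk functions are thus uniformly Lipschitz in $v$. Replacing $\mathcal W$ by a fine finite net therefore changes the minimax risk by a uniformly small amount, and we may assume that $\mathcal W$ is finite. The first claim is then the minimax theorem.

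Let $\Lambda_v$ be the likelihood ratio of $v$ against the zero function. The Bayes risk of a prior $\pi$ is

$$
\mathbb E_0\int_S\min_a\sum_v\pi(v)\Lambda_v|a-v(x)|^p\,dx .
$$

This is the expectation of a Lipschitz function of the vector $(\Lambda_v)$. If $\Pi$ is the Poisson process, then

$$\log\Lambda_v=-s\int v\,(d\Pi-bs^{-2}dx)-\frac b2\int v^2+O(s).$$

By the central limit theorem, $(\Lambda_v)$ converges in law to its counterpart in $\mathcal E_0(b)$. All these variables and their limits have mean one, so they are uniformly integrable, and the Bayes risks converge. The Bayes risks are uniformly Lipschitz in $\pi$, so the convergence is uniform in $\pi$. ∎

**Lemma A.2.** *We have $\kappa>0$, $r(Q_L,I,1)/L^d\to\kappa$, and*

$$
\sup_D\frac{r(D,A,b)}{|D|}=\kappa\Big(\frac{\det A}{b^2}\Big)^\alpha.\tag{4}
$$

*The value $\kappa=\infty$ is not yet excluded.*

*Proof.* Any two-point prior shows that $\kappa>0$. Given $D$, pack $Q_L$ with translates of $D$ that have disjoint closures and fill a fraction $1-o(1)$. Convexity is a local property, so a sum of perturbations, one in each translate, lies in $\mathcal V(Q_L,I)$. Product priors and Lemma A.1 give $\liminf r(Q_L,I,1)/L^d\ge r(D,I,1)/|D|$. This proves the second claim.

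For (4), put $\sigma=(\det A/b^2)^{1/(d+4)}$ and $T=\sigma^{1/2}A^{-1/2}$. The map $v\mapsto v(T\cdot)/\sigma$ takes $\mathcal V(D,A)$ onto $\mathcal V(T^{-1}D,I)$. It changes $b$ into $b\sigma^2\det T=1$ and divides the loss per unit volume by $\sigma^p$. ∎

**Numerical bounds for $d=1$.** On an interval of length $L$, replace $q_1$ either by its chord or by the maximum of its two endpoint tangents. The difference $\Delta$ is a triangle with $\|\Delta\|_1=L^3/8$ and $\|\Delta\|_2^2=L^5/48$. The uniform prior on these two functions has Bayes risk at least $p^{-1}\|\Delta\|_p^p\,\Phi(-\|\Delta\|_2/2)$, where $\Phi$ is the standard normal distribution function. Taking $L=5/2$ gives $\kappa_{1,1}\ge0.185$, and $L=3$ gives $\kappa_{1,2}\ge0.109$.

For an upper bound, extend $Y$ by pure noise and estimate $q_1+v$ by smoothing $q_1dx+dY$ with the Epanechnikov kernel on $[-a,a]$. By convexity the bias is nonnegative. Its integral over $D+[-a,a]$ is $(|D|+2a)a^2/10$. The stochastic error has mean absolute value $(6/(5\pi a))^{1/2}$. With $a=6/5$ we get $\kappa_{1,1}\le0.144+\pi^{-1/2}<0.709$.

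## B Proof of Theorem 4.1: the lower bound

From now on $h=n^{-1/(d+4)}$, so that $n^{-2\alpha}=h^{2p}$ and $nh^d=h^{-4}$. We repeatedly use

$$
\min(e^{-a},e^{-a'})\,|a-a'|^p\le p^p\,|e^{-a/p}-e^{-a'/p}|^p\le\max(e^{-a},e^{-a'})\,|a-a'|^p.\tag{5}
$$

**Reduction to smooth potentials.** Let $\varphi_\tau$ be the standard mollifier on the ball of radius $\tau$. The convex function $\psi_\tau=\psi_0*\varphi_\tau$ is smooth in the interior of its domain. It satisfies $\psi_\tau\ge\psi_0$ and converges to $\psi_0$ on $U(f_0)$. Hence the normalized densities $f_\tau\propto e^{-\psi_\tau}$ converge to $f_0$ in $L_1$.

Moreover, $\nabla^2\psi_\tau\succeq(\nabla^2\psi_0)*\varphi_\tau$, and the right side tends to $\nabla^2\psi_0$ almost everywhere. Fatou's lemma gives $\liminf\Omega(f_\tau)\ge\Omega(f_0)$. Since $B(f_\tau,\delta/2)\subset B(f_0,\delta)$ for small $\tau$, we may assume that $\psi_0$ is smooth on $U(f_0)$. We may also assume that $\Omega(f_0)>0$.

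**The prior.** Fix $\varepsilon\in(0,1/4)$, $0<\kappa'<\kappa$ and $\Omega'<\Omega(f_0)$. Approximating $\Omega(f_0)$ by Riemann sums, we find finitely many disjoint closed cubes $G_i\subset U(f_0)$, matrices $A_i\succ0$ and numbers $b_i>0$ such that

$$
A_i\preceq\nabla^2\psi_0\preceq2A_i\quad\text{and}\quad(1-\varepsilon)b_i<f_0<b_i\quad\text{on }G_i,
$$

and such that the numbers $\omega_i=|G_i|\,b_i^{1-2\alpha}(\det A_i)^\alpha$ satisfy $\sum_i\omega_i\ge\Omega'$.

By Lemmas A.1 and A.2 there are a parallelepiped $D_i$ and a finitely supported prior $\pi_i$ on $\mathcal V(D_i,A_i)$ whose Bayes risk in $\mathcal E_0((1+\varepsilon)b_i)$ exceeds

$$\kappa'|D_i|(\det A_i)^\alpha((1+\varepsilon)b_i)^{-2\alpha}.$$

Fill a fraction $1-o(1)$ of each $G_i$ with cells $x_j+hD_i$ whose closures are disjoint and lie in the interior of $G_i$. Draw $v_j\sim\pi_i$ independently for all cells and put

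$$
V(x)=\sum_jh^2v_j\Big(\frac{x-x_j}h\Big),\qquad Z=\int f_0e^{-V},\qquad f=\frac{f_0e^{-V}}Z .
$$

Near the closure of cell $j$, the function $\psi_0+V$ is the sum of the convex functions $\psi_0-q_{A_i}(\cdot-x_j)$ and $h^2(q_{A_i}+v_j)((\cdot-x_j)/h)$. Thus $f\in\mathcal F_d$, and $f\in B(f_0,\delta)$ for large $n$.

**Lemma B.1.** *For each $i$ and every sequence of estimators, the Bayes risk under this prior satisfies*

$$
\liminf_n\ h^{-2p}\,\mathbb E\,\ell_p(\hat f,f;G_i)\ge p^{-p}(1-2\varepsilon)\kappa'\omega_i .
$$

*Proof.* We may assume that $\hat f\le b_i$ on $G_i$. Put $z=\mathbb EZ=1+O(h^2)$ and $g=f_0e^{-V}/z$. There are $O(h^{-d})$ cells, and they change $Z$ by independent amounts of size $O(h^{d+2})$. Hence $\operatorname{Var}Z=O(1/n)$ and

$$(\mathbb E\,\ell_p(f,g))^{1/p}=O(n^{-1/2})=o(h^2).$$

A Poisson process with intensity $(1+\varepsilon)ng$ supplies $n$ independent observations from $f$, except with exponentially small probability. By Minkowski's inequality it therefore suffices to prove the bound for estimators $\hat g$ of $g$ based on this process.

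The pairs formed by $v_j$ and the process in cell $j$ are independent of each other and of the process outside the cells. So the cells can be treated separately. In the coordinate $y=(x-x_j)/h$, the process in cell $j$ has intensity $(1+\varepsilon)h^{-4}(f_0/z)e^{-h^2v_j}$. For large $n$ this is a thinning, with known probabilities, of $\mathcal E_{h^2}((1+\varepsilon)b_i)$. Thinning cannot lower the Bayes risk.

Truncate $\hat g(x)$ to the range of possible values of $g(x)$ and write $\hat g=(f_0/z)e^{-h^2\hat v}$. By (5), the loss on the cell is at least

$$p^{-p}(1-\varepsilon)b_i\,h^{2p+d}\int_{D_i}|\hat v-v_j|^p .$$

Apply Lemma A.1, sum over the cells in $G_i$, and use $(1-\varepsilon)(1+\varepsilon)^{-2\alpha}\ge1-2\varepsilon$. ∎

Summing over $i$ and letting $\varepsilon\downarrow0$, $\kappa'\uparrow\kappa$ and $\Omega'\uparrow\Omega(f_0)$, we obtain, for every $f_0\in\mathcal F_d$ and $\delta>0$,

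$$
\liminf_n\ n^{2\alpha}R_n(B(f_0,\delta))\ge p^{-p}\kappa\,\Omega(f_0).\tag{6}
$$

## C Proof of Theorem 4.1: the upper bound

The loss is additive over disjoint regions, so we may use a different estimator on each region. We first treat the region near and beyond the boundary of $U(f_0)$, and then a small interior cube.

### C.1 Regions of small probability

The first lemma uses the minimum distance estimator of Yatracos (1985).

**Lemma C.1.** *Let $\mathcal G\subset\mathcal F_d$ have an envelope $e^{a'-a|x|}$. Let $S$ be measurable and $\eta\in(0,1]$. There is an estimator $\check f$ with values in $\mathcal G$ such that, for large $n$ and all $f\in\mathcal G$, with probability at least $1-2/n$,*

$$
\int_S|\check f-f|\le Ch^2\Big(\eta+\eta^{-d/4}\Big(\int_Sf\Big)^{1/2}\Big).
$$

*The constant $C$ depends only on $a$, $a'$ and $d$.*

*Proof.* We first bound the entropy of $\mathcal G$. The distance $\|f-g\|_1$ is the integral of $e^{-y}\,dx\,dy$ over the symmetric difference of the epigraphs of the two potentials. All these epigraphs lie in the cone $\{y\ge a|x|-a'\}$. At heights $y\in[k,k+1)$ this cone meets at most $C(1+|k|)^d$ unit lattice cubes, and it meets none if $k<-a'-1$.

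In each such cube apply (F3) with accuracy $te^{k/2}$, using a single set when this accuracy exceeds 1. The total error and the total log-cardinality are bounded by

$$Ct\sum_k(1+|k|)^de^{-k/2}\qquad\text{and}\qquad Ct^{-d/2}\sum_k(1+|k|)^de^{-kd/4}.$$

Both series converge. Hence $\mathcal G$ has an $L_1$ $t$-net $\mathcal N\subset\mathcal G$ with $\log\#\mathcal N\le Ct^{-d/2}$.

Take $t=\eta h^2$ and consider the sets $T=S\cap\{g>g'\}$ with $g,g'\in\mathcal N$. Let $\check f$ minimize $\max_T|\int_Tg-\mathbb P_nT|$ over $g\in\mathcal N$. Put $\Delta=\max_T|\int_Tf-\mathbb P_nT|$, and let $g_0\in\mathcal N$ be within $t$ of $f$. Then $|\int_T(\check f-g_0)|\le2(t+\Delta)$ for every $T$. The two sets defined by $\check f$ and $g_0$ give $\int_S|\check f-f|\le5t+4\Delta$.

With $H=\log(n\,\#\mathcal N)$, Bernstein's inequality gives $\Delta\le C\{(n^{-1}H\int_Sf)^{1/2}+H/n\}$ with probability at least $1-2/n$. Since $H/n\le C\eta^{-d/2}h^4$, the claim follows. ∎

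**Lemma C.2.** *For every $\varepsilon>0$ there are $\delta>0$, a finite union $K\subset U(f_0)$ of closed dyadic cubes, and estimators such that*

$$\limsup_n\ h^{-2p}\sup_{f\in B(f_0,\delta)}\mathbb E\,\ell_p(\hat f,f;K^c)\le\varepsilon .$$

*Proof.* By the choice of $K$ and $\delta$ we can make $\sup_{B(f_0,\delta)}\int_{K^c}f$ as small as we like. Under C1, apply Lemma C.1 and (F2), choosing $\eta$ first.

Under C2 take $K$ to be an interval, and let $S$ be one of the two complementary half-lines. Put $P=\int_Sf$ and let $N$ be the number of observations in $S$. Given $N$, these observations have the log-concave density $f1_S/P$. Use $(N/n)\hat f_N$, where $\hat f_N$ is their MLE, or zero if $N\le1$. By (2), the risk on $S$ is at most

$$
2\,\mathbb E\big((N/n)^{1/2}-P^{1/2}\big)^2+\frac Cn\,\mathbb EN^{1/5}\le\frac2n+CP^{1/5}n^{-4/5}.\qquad∎
$$

### C.2 The pilot estimator

**Lemma C.3.** *Let $\mathcal G$ be a class of densities with values in $[b/2,b]$ on a cube $G$. Let $\mathcal N\subset\mathcal G$ be finite, with potentials that form a $(t/10)$-net in supremum norm on $G$. From $m\ge2$ observations one can choose $\tilde f=e^{-\tilde\psi}\in\mathcal N$ such that, for every $f=e^{-\psi}\in\mathcal G$, with probability at least $1-2/m$,*

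$$
\int_G|\tilde\psi-\psi|^2\,1\{|\tilde\psi-\psi|>t\}\le\frac{C\log(m\,\#\mathcal N)}{mb}.
$$

*The constant $C$ is absolute.*

*Proof.* Put $t'=bt/10$ and $H=\log(m\,\#\mathcal N)$. Some $g_0\in\mathcal N$ satisfies $|g_0-f|\le t'$ on $G$. Consider the functions

$$\phi=(g-g')\,1_{G\cap\{|g-g'|>4t'\}},\qquad g,g'\in\mathcal N .$$

By Bernstein's inequality, with probability at least $1-2/m$ all of them satisfy

$$\Big|\mathbb P_m\phi-\int\phi f\Big|\le e(\phi):=C\big\{\|\phi\|_2(bH/m)^{1/2}+bH/m\big\}.$$

Let $\tilde f$ be any $g\in\mathcal N$ with $|\int\phi g-\mathbb P_m\phi|\le t'\|\phi\|_1+e(\phi)$ for all $\phi$. If there is none, choose it arbitrarily in $\mathcal N$. On the above event $g_0$ qualifies. The function $\phi$ of the pair $(\tilde f,g_0)$ then satisfies

$$
\|\phi\|_2^2=\int\phi\,(\tilde f-g_0)\le2t'\|\phi\|_1+2e(\phi)\le\tfrac12\|\phi\|_2^2+2e(\phi),
$$

so that $\|\phi\|_2^2\le CbH/m$. Where $|\tilde\psi-\psi|>t$ we have $|\tilde f-f|\ge\frac b2|\tilde\psi-\psi|>5t'$, and hence $|\tilde f-f|\le\frac54|\phi|$. This gives the claim. ∎

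Divide the set $K$ of Lemma C.2 into small cubes, and on each apply Lemma C.3 with $m=n$ and $t=h^2$. By (F1), (F3) and (5), this shows that $R_n(B(f_0,\delta))=O(h^{2p})$ for small $\delta$. Then (6) at a normal density gives $\kappa<\infty$, and (6) in general gives $\Omega(f_0)<\infty$.

### C.3 Convex functions are nearly quadratic on most blocks

The next two lemmas are a form of quantitative differentiation (compare Cheeger, 2012). Let $Q=Q_1$, let $Q'$ be an open cube with closure in $Q$, and let $\chi:\mathbb R^d\to[0,1]$ be smooth with support in $Q'$. Cubes in partitions are taken half-open.

**Lemma C.4.** *Given $M,\varepsilon>0$, there is an integer $k\ge2$ with the following property. Let $u$ and $\tilde u$ be convex near $\bar Q$, and let $A\succeq0$ satisfy $\operatorname{tr}A\le M$. Suppose that*

1. *$\|D^2\tilde u(S)/|S|-A\|\le1/k$ for each of the $k^d$ subcubes $S$ of side $1/k$;*
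2. *$|\{x\in Q:|u-\tilde u|>1/k\}|\le1/k$.*

*Let $l$ be a supporting affine function of $\tilde u$ at $0$, and put $v=u-l-q_A$. Then $v$ is bounded by 1 and 1-Lipschitz on $Q'$, and $\chi v\in\mathcal V(Q,A+\varepsilon I)$.*

*Proof.* Suppose that there is a counterexample for each $k$. We pass to subsequences freely, and first assume that $A_k\to A$. By condition 1, the measures $D^2\tilde u_k$ have bounded mass and converge vaguely on $Q$ to $A\,dx$.

Two applications of Poincaré's inequality show that the $\tilde u_k$ are bounded in $L_1(Q)$ after subtraction of affine functions. Being convex, they then converge locally uniformly along a subsequence. The limit has Hessian $A$. When convex functions converge to a smooth limit, their subgradients converge locally uniformly (Rockafellar, 1970, Theorem 24.5). Hence $\tilde u_k-l_k\to q_A$ locally uniformly.

By condition 2, $u_k-l_k\to q_A$ in measure, and thus almost everywhere along a subsequence. By convexity the convergence is locally uniform (Rockafellar, 1970, Theorem 10.8), again together with the subgradients. So $v_k$ and $\nabla v_k$ tend to zero uniformly on $Q'$. The distributional Hessian of $q_{A_k+\varepsilon I}+\chi v_k$ is

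$$
\chi D^2u_k+(1-\chi)A_k+\varepsilon I+\nabla\chi\nabla v_k^\top+\nabla v_k\nabla\chi^\top+v_k\nabla^2\chi .
$$

This is positive semidefinite for large $k$, which is a contradiction. ∎

**Lemma C.5.** *Given $M_0,M,k,\eta>0$, there is an integer $J$ with the following property. If $H_0,\dots,H_J$ is a martingale of positive semidefinite matrices with $\mathbb E\operatorname{tr}H_0\le M_0$, then for some $j<J$,*

$$\mathbb P\big(\operatorname{tr}H_j\le M,\ \|H_{j+1}-H_j\|>1/k\big)\le\eta k^{-d}.$$

*Proof.* The function $\Psi(H)=(1+\|H\|^2)^{1/2}$ is smooth and strictly convex. Hence

$$\Psi(H')-\Psi(H)-\langle\nabla\Psi(H),H'-H\rangle$$

is nonnegative. It is at least some $c(M,k)>0$ when $H\succeq0$, $\operatorname{tr}H\le M$ and $\|H'-H\|>1/k$. Take expectations along the martingale and sum over $j$. Since $1\le\mathbb E\Psi(H_j)\le1+M_0$, the $J$ probabilities add up to at most $M_0/c(M,k)$. ∎

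### C.4 The risk on an interior cube

**Proposition C.6.** *Let $G\subset U(f_0)$ be a closed cube. Put $f_-=\min_Gf_0$ and $f_+=\max_Gf_0$, and assume that $f_+<2f_-$. Then*

$$
\lim_{\delta\downarrow0}\limsup_n\ h^{-2p}\inf_{\hat f}\sup_{f\in B(f_0,\delta)}\mathbb E\,\ell_p(\hat f,f;G)\le p^{-p}\kappa\,\frac{f_+}{f_-^{2\alpha}}\,|G|\,\det\Big(\frac{D^2\psi_0(G)}{|G|}\Big)^\alpha .
$$

*Proof.* Fix a small $\varepsilon>0$. By (F1) we can choose $\delta$ so that every $f\in B(f_0,\delta)$ satisfies $|f/f_0-1|\le\varepsilon/2$ on $G$ and

$$
D^2\psi(G)\preceq D^2\psi_0(G)+\varepsilon|G|I.\tag{7}
$$

For (7), use $\int\theta\,dD^2\psi=\int\psi\,\nabla^2\theta$ with a smooth $\theta$, $1_G\le\theta\le1$, supported close to $G$. Below, $C$ depends only on $G$ and $f_0$.

*Choice of constants.* Fix $\lambda\ge1$ and $\eta\in(0,1)$. Choose $Q'$ and $\chi$ so that $|\{\chi=1\}|\ge1-\eta$. Let $M_0$ be twice the trace of the right side of (7) divided by $|G|$, and let $M=M_0/\eta$. Take $k$ from Lemma C.4 and then $J$ from Lemma C.5. Finally, take $L$ so large that $L^2\ge k\lambda$ and $k^3/(\varepsilon L^4)\le\eta$. None of these quantities depends on $n$.

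*Step 1: the pilot.* Apply Lemma C.3 to $B(f_0,\delta)$ with $t=\lambda h^2$, using the first $\lceil\varepsilon n\rceil$ observations. Put $N=\{x\in G:|\tilde\psi-\psi|>\lambda h^2\}$. By (F3), outside an event of probability $O(1/n)$,

$$
\int_N|\tilde\psi-\psi|^2\le C\varepsilon^{-1}\lambda^{-d/2}h^4,\qquad\text{and hence}\qquad\int_N|\tilde\psi-\psi|^p\le C\varepsilon^{-1}\lambda^{-d/2}h^{2p}.\tag{8}
$$

Our final estimator will be bounded, so that event contributes $o(h^{2p})$ to the risk. We condition on a pilot for which (8) holds.

*Step 2: the block size.* Consider nested grids of levels $j=0,\dots,J$, whose cubes have side $L_jh$ with $L_j=Lk^{J-j}$. Let $G_n$ be the union of the cubes of level 0 contained in $G$, so that $|G_n|\to|G|$. For a cube $S$ put $A_S=D^2\tilde\psi(S)/|S|$.

Take a uniform random point of $G_n$, and let $H_j=A_S$ for the cube $S$ of level $j$ that contains it. This is a martingale, and $\mathbb E\operatorname{tr}H_0\le M_0$ for large $n$ by (7). Take the first $j$ provided by Lemma C.5, and call the cubes of that level in $G_n$ *blocks*.

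A block $S$ is *regular* if $\operatorname{tr}A_S\le M$ and $\|A_{S'}-A_S\|\le1/k$ for each of its $k^d$ children $S'$. Both $j$ and the regular blocks are determined by the pilot. By Markov's inequality and Lemma C.5, the other blocks have total volume at most $2\eta|G|$.

A block $S$ is *exceptional* if $|\tilde\psi-\psi|>(L_jh)^2/k$ on more than a fraction $1/k$ of $S$. Such points lie in $N$. By (8), the exceptional blocks have total volume at most $Ck^3/(\varepsilon L^4)\le C\eta$.

*Step 3: estimation on a regular block.* Let $S$ be regular with centre $x_S$. Let $l$ be a supporting affine function of $\tilde\psi$ at $x_S$, and put

$$
P_S=l+q_{A_S}(\cdot-x_S),\qquad v_S(y)=h^{-2}(\psi-P_S)(x_S+hy),\qquad\chi_j=\chi(\cdot/L_j).
$$

From a fixed finite set of matrices choose $A'$ with $A_S+\varepsilon I\preceq A'\preceq A_S+2\varepsilon I$. Let $\mathcal W$ be the class of functions $v$ on $L_jQ'$ that are bounded by $L_j^2$, are $L_j$-Lipschitz, and satisfy $\chi_jv\in\mathcal V(Q_{L_j},A')$. This class is totally bounded.

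If $S$ is not exceptional, then $v_S\in\mathcal W$. This is Lemma C.4, applied to $u(z)=\psi(x_S+L_jhz)/(L_jh)^2$ and to the same rescaling of $\tilde\psi$.

From the remaining observations we generate a Poisson process with intensity $(1-2\varepsilon)nf$. This fails with exponentially small probability, in which case we return the pilot. In the coordinate $y$, the intensity on $S$ is $(1-2\varepsilon)h^{-4}e^{-P_S}e^{-h^2v_S}$. For large $n$ the known factor $e^{-P_S}$ is at least $(1-\varepsilon)f_-$ on $S$. Thinning therefore produces $\mathcal E_{h^2}(b)$ on $L_jQ'$, with $b=(1-3\varepsilon)f_-$.

Now consider the limit experiment $\mathcal E_0(b)$ over $\mathcal W$, with the loss integrated over $\{\chi_j=1\}$. Given $Y$ and an independent white noise $dW'$ on $Q_{L_j}$, form

$$dY'=\chi_j\,dY+b^{-1/2}(1-\chi_j^2)^{1/2}\,dW'.$$

This is exactly (3) with the signal $\chi_jv\in\mathcal V(Q_{L_j},A')$. So the minimax risk over $\mathcal W$ is at most $r(Q_{L_j},A',b)$.

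Only finitely many pairs $(j,A')$ occur. By (4) and Lemma A.1, for large $n$ there are therefore estimators $\hat v_S$ with

$$
\mathbb E\int_{\{\chi_j=1\}}|\hat v_S-v_S|^p\le(1+\varepsilon)\,\kappa\,L_j^d\,b^{-2\alpha}\det(A_S+2\varepsilon I)^\alpha\qquad\text{whenever }v_S\in\mathcal W.\tag{9}
$$

*Step 4: assembly.* Call $x_S+h\{\chi_j=1\}$ the core of $S$. Put $\bar\psi=P_S+h^2\hat v_S((\cdot-x_S)/h)$ on the core of each regular block, and $\bar\psi=\tilde\psi$ elsewhere. Let $\hat\psi$ be $\bar\psi$ truncated to $[\tilde\psi-\lambda h^2,\tilde\psi+\lambda h^2]$. Then

$$
|\hat\psi-\psi|\le2|\tilde\psi-\psi|\ \text{ on }N,\qquad|\hat\psi-\psi|\le\min\{|\bar\psi-\psi|,\,2\lambda h^2\}\ \text{ on }G\setminus N .
$$

The cores of the regular, non-exceptional blocks cover all of $G$ except a volume $C\eta+o(1)$. By (8) and (9),

$$
h^{-2p}\,\mathbb E\int_G|\hat\psi-\psi|^p\le\frac{(1+\varepsilon)\kappa}{b^{2\alpha}}\sum_S|S|\det(A_S+2\varepsilon I)^\alpha+C\lambda^p\eta+\frac{C}{\varepsilon\lambda^{d/2}}+o(1),
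$$

where the sum runs over all blocks. Since $d\alpha<1$, the function $\det^\alpha$ is concave and increasing on positive semidefinite matrices. By Jensen's inequality and (7), the sum is at most

$$|G|\det\big(D^2\psi_0(G)/|G|+3\varepsilon I\big)^\alpha+o(1).$$

By (5), $\ell_p(e^{-\hat\psi},f;G)\le p^{-p}(1+\varepsilon)f_+\int_G|\hat\psi-\psi|^p$ for large $n$. All these bounds are uniform over $f\in B(f_0,\delta)$. Let $n\to\infty$, then $\eta\downarrow0$, then $\lambda\to\infty$, and finally $\varepsilon\downarrow0$. ∎

**End of the proof of Theorem 4.1.** Take $K$ from Lemma C.2. Divide it into dyadic cubes $G$ of side $2^{-m}$ and add the bounds of Proposition C.6.

As $m\to\infty$, the step functions equal to $D^2\psi_0(G)/|G|$ on $G$ converge almost everywhere to $\nabla^2\psi_0$, by the differentiation theorem for measures. Their traces are bounded in $L_1(K)$. Since $\det^\alpha\le\operatorname{tr}^{d\alpha}$ and $d\alpha<1$, the powers $\det^\alpha$ are uniformly integrable. The sum of the bounds therefore tends to

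$$p^{-p}\kappa\int_Kf_0^{1-2\alpha}(\det\nabla^2\psi_0)^\alpha\le p^{-p}\kappa\,\Omega(f_0).$$

The region $K^c$ adds at most $\varepsilon$, which is arbitrary. Together with (6), this proves the theorem. ∎

## D Proof of Theorem 4.2

**The global limit.** If $f_k\to f_0$ in $L_1$, then $B(f_k,\delta/2)\subset B(f_0,\delta)$ for large $k$. By Theorem 4.1, $\Omega$ is therefore upper semicontinuous. By affine invariance and (F2), it attains a finite maximum $\Omega^*$. The lower bound follows from (6).

For the upper bound fix $\varepsilon>0$. By Theorem 4.1 and compactness, $\mathcal K$ is covered by finitely many balls $B(g_i,\delta_i/2)$ with

$$\limsup_n\ n^{2\alpha}R_n(B(g_i,\delta_i))\le p^{-p}\kappa\,\Omega^*+\varepsilon .$$

Replacing an estimator by zero when its integral exceeds 4 does not increase its loss. We may thus assume that all losses are at most 5.

Use the mean and covariance of $\lceil\varepsilon n\rceil$ observations to standardize the others. By (F2), isotropic log-concave laws have uniformly bounded fourth moments. By Chebyshev's inequality, the standardized density then lies in $\mathcal K$ with probability $1-O(1/n)$, uniformly over $\mathcal F_d$.

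Apply Lemma C.1 with $\mathcal G=\mathcal K$ and $S=\mathbb R^d$ to another $\lceil\varepsilon n\rceil$ observations, and choose $i$ with $\check f\in B(g_i,\delta_i/2)$. With probability $1-O(1/n)$ the standardized density lies in $B(g_i,\delta_i)$. Apply the estimator for that ball to the remaining data and transform back. Since $1/n=o(n^{-2\alpha})$, we get

$$\limsup_n\ n^{2\alpha}R_n(\mathcal F_d)\le(1-2\varepsilon)^{-2\alpha}(p^{-p}\kappa\,\Omega^*+\varepsilon).$$

Let $\varepsilon\downarrow0$.

**The maximizers for $d=1$.** Let $F$ be the distribution function of $f$. On $(0,1)$ put

$$I=f\circ F^{-1},\qquad V=(\psi''/f^2)\circ F^{-1},$$

where $\psi''=\nabla^2\psi$. Then $\Omega(f)=\int_0^1V^\alpha$. The function $I$ is positive and concave, with $I'=-\psi'\circ F^{-1}$ (compare Bobkov, 1996). The absolutely continuous part of the measure $-I''$ has density $VI$. This leads to an extremal Sturm–Liouville problem of the type studied by Egorov and Kondrat'ev (1996), which we solve directly.

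For Lipschitz $y$ with compact support in $(0,1)$, integration by parts gives Picone's identity, and hence

$$
\int\Big(y'-y\frac{I'}I\Big)^2=\int y'^2-\int\frac{y^2}I\,d(-I')\le\int y'^2-\int Vy^2 .
$$

Let $I_*$ and $V_*$ belong to $f_*$. Take $y=(I_*-t)_+$ and let $t\downarrow0$. Monotone convergence and Fatou's lemma give

$$
\int VI_*^2+\int\Big(I_*'-I_*\frac{I'}I\Big)^2\le\int I_*'^2=\int V_*I_*^2.\tag{10}
$$

The last equality reads $\int\psi_*'^2f_*=\int\psi_*''f_*$. It holds, with both sides finite, because $\gamma>1$.

In the variable $x$ we have $\psi_*''=\gamma\cos^{-2}x$ and $V_*=\gamma c_\gamma^2\cos^{-2/\alpha}x$. Thus $V_*^{\alpha-1}=cI_*^2$ for a constant $c>0$. Concavity of $t\mapsto t^\alpha$ and (10) give

$$
\Omega(f)-\Omega(f_*)\le\alpha c\int(V-V_*)I_*^2\le-\alpha c\int\Big(I_*'-I_*\frac{I'}I\Big)^2 .
$$

So $f_*$ is a maximizer. Equality forces $I/I_*$ to be constant, which means that $f$ is an affine image of $f_*$. Finally, $\Omega(f_*)=\gamma^\alpha c_\gamma^{2\alpha-1}c_{\gamma-2}$ and $c_{\gamma-2}=\gamma c_\gamma/(\gamma-1)$.

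**Symmetry for $d\ge2$.** We adapt the classical symmetrization argument for affine surface area (see Hug, 1996, also for curvature in graph coordinates). Here $p=1$. Put $\beta=1-(d+2)\alpha=2/(d+4)$.

Let $E=\{(x,t):t\ge\psi(x)\}$. Let $\mathsf k$ be the generalized Gauss curvature of $\partial E$, and $\nu_t$ the last coordinate of its unit normal. Almost everywhere over $U(f)$ we have $\mathsf k=|\nu_t|^{d+2}\det\nabla^2\psi$ and $dx=|\nu_t|\,d\mathcal H^d$. Almost everywhere on the rest of $\partial E$ we have $\nu_t=0$. Therefore

$$\Omega(f)=\int_{\partial E}e^{-(1-2\alpha)t}\,\mathsf k^\alpha\,|\nu_t|^\beta\,d\mathcal H^d .$$

Now write $E=\{-g_2(y)\le x_1\le g_1(y)\}$, where $y=(x_2,\dots,x_d,t)$ ranges over the projection $P$ of $E$. The functions $g_i$ are concave and nondecreasing in $t$. Up to a null set, the part of $\partial E$ over $\partial P$ consists of segments, so $\mathsf k=0$ there. Using the two graphs as coordinates gives

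$$
\Omega(f)=\sum_{i=1}^2\int_Pe^{-(1-2\alpha)t}\det(-\nabla^2g_i)^\alpha\,(\partial_tg_i)^\beta\,dy .
$$

The integrand is concave in $(-\nabla^2g_i,\partial_tg_i)$, because $\det^{1/d}$ is concave and $d\alpha+\beta<1$. Steiner symmetrization of $f$ in the direction $x_1$ replaces both $g_i$ by $(g_1+g_2)/2$. It therefore preserves $\mathcal F_d$ and does not decrease $\Omega$. The same holds in every direction.

A suitable sequence of Steiner symmetrizations converges in $L_1$ to the symmetric decreasing rearrangement (see Volčič, 2013), which is again log-concave. By upper semicontinuity, the rearrangement of a maximizer is a maximizer. ∎

## E Proof of Theorem 6.1

As in Appendix B, we may assume that $\psi_0$ is smooth and $\Omega(f_0)>0$. We use the prior constructed there, with $\kappa'\ge\kappa/2$.

**Normalization.** Fix one interval $G=G_i$. Rescale the axis so that $A_i=1$. This leaves $\omega_i$ unchanged, and the MLE is equivariant. Write $b=b_i$ and $\rho=(nb)^{-1/5}$, and divide all densities and $\mathbb P_n$ by $b$. Let $\mu=D^2\psi$, where $\psi$ is the potential of the random density $f$. For large $n$ we then have, on $G$,

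$$
\tfrac12\le f\le1,\qquad\psi-\psi_0=O(\rho^2),\qquad\psi'-\psi_0'=O(\rho),\qquad\mu(G)\le2|G| .
$$

Given $f$, we also have $\operatorname{Var}\mathbb P_n\phi=\rho^5\{\int\phi^2f-b(\int\phi f)^2\}$.

In this appendix $c,C,c_1,\dots$ are absolute constants. The $O$ and $o$ terms may depend on $f_0$ and the prior. Put

$$\mathcal R(\hat f)=\frac{\mathbb E\,\ell_2(\hat f,f;G)}{|G|\rho^4}.$$

In the original units this is the Bayes risk on $G$ divided by $\omega_in^{-4/5}$. By Lemma B.1, every sequence of estimators satisfies

$$
\liminf\mathcal R\ge(1-2\varepsilon)\kappa'/4\ge\kappa/16.\tag{11}
$$

It suffices to prove the following claim.

*Along any subsequence with $\mathcal R(\hat f_n)\le\kappa$, some estimator has $\mathcal R\le\mathcal R(\hat f_n)-c_3+o(1)$.*

Indeed, the claim and (11) give $\liminf\mathcal R(\hat f_n)\ge\min\{\kappa,(1-2\varepsilon)\kappa'/4+c_3\}$. We then sum over $i$ and let $\varepsilon\downarrow0$, $\kappa'\uparrow\kappa$ and $\Omega'\uparrow\Omega(f_0)$.

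Divide $G$, up to a remainder shorter than $\rho$, into half-open intervals $J$ of length $\rho$. Let $3J$ and $5J$ be their concentric enlargements.

**Step 1: the curvature is spread over many intervals.** We show that otherwise an estimator would violate (11).

After subtracting a tangent of $\psi_0$, the possible potentials are bounded by $C|G|^2$ and are $C|G|$-Lipschitz on $G$. By (F3) and scaling, they have $t$-nets of log-cardinality at most $C|G|t^{-1/2}$. Lemma C.3 with $t=\lambda\rho^2$ thus gives a pilot $\tilde f$ such that, with probability at least $1-2/n$,

$$\int_G|\tilde\psi-\psi|^2\,1\{|\tilde\psi-\psi|>\lambda\rho^2\}\le C|G|\lambda^{-1/2}\rho^4 .$$

For $a\ge1$ put $I_x=[x-a\rho,x+a\rho]$. When $I_x\subset G$, define

$$\bar f(x)=\frac1{2a\rho}\int_{I_x}e^{\psi_0'(x)(y-x)}\,d\mathbb P_n(y),$$

and put $\bar f=\tilde f$ otherwise. In the first case the variance of $\bar f(x)$ is at most $C\rho^4/a$. Since $\psi(y)-\psi(x)-\psi_0'(x)(y-x)=O(\rho^2)$ on $I_x$, its bias is $-f(x)$ times the average of $\psi-\psi(x)$ over $I_x$, up to $O(\rho^4)$. That average lies between $0$ and $a\rho\,\mu(I_x)$.

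Truncate $\bar f$ to $[\tilde f-\lambda\rho^2,\tilde f+\lambda\rho^2]$ and argue as in Step 4 of Proposition C.6. Applying (11) to the resulting estimator gives

$$
\frac\kappa{16}\le C\Big(\frac1{\sqrt\lambda}+\frac1a\Big)+\frac C{|G|}\,\mathbb E\int_G\min\Big\{\frac{a\,\mu(I_x)}\rho,\lambda\Big\}^2dx+o(1).
$$

Fix absolute $\lambda$ and $a$ for which the first term on the right is at most $\kappa/32$. The function $t\mapsto\min(t,\rho)$ is subadditive, and each $J$ meets $I_x$ only for $x$ in a set of length $(2a+1)\rho$. Hence, for large $n$,

$$\mathbb E\sum_J\min\{\mu(J),\rho\}\ge c_1|G| .$$

Put $M=40/c_1$, and call $J$ *tame* if $5J\subset G$ and $\mu(5J)\le M\rho$. At most $10|G|/(M\rho)+O(1)$ intervals are not tame. So, for large $n$,

$$
\mathbb E\sum_{J\text{ tame}}\mu(J)\ge c_1|G|/2.\tag{12}
$$

**Step 2: part of the curvature lies away from the knots.** For $T\ge100M$, call a tame $J$ *spoiled* if $\sup_{3J}|\hat\psi_n-\psi|>T\rho^2$.

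Let $J$ be spoiled. On $5J$, the potential $\psi$ is within $5M\rho^2$ of an affine function $l$. Put $g=(\hat\psi_n-l)/\rho^2$ and $T'=0.95T$. The function $g$ is convex, and there are two cases.

- If $g\ge T'$ at some point of $3J$, then $g\ge T'$ on an interval of length $\rho$ on one side of that point.
- Otherwise $g<T'$ on $3J$ and $g(x_0)\le-T'$ for some $x_0\in3J$. Then $g\le-T'/2$ on $x_0+(3J-x_0)/4$.

In both cases $|\hat\psi_n-\psi|\ge T\rho^2/4$ on a subinterval of $5J$ of length $3\rho/4$. Thus $\ell_2(\hat f_n,f;5J)\ge cT^2\rho^5$ for large $n$. Since $\mathcal R(\hat f_n)\le\kappa$, we can fix an absolute $T$ for which

$$
\mathbb E\sum_{J\text{ spoiled}}\mu(J)\le CM|G|/T^2\le c_1|G|/40.\tag{13}
$$

Now fix $f$, a tame $J$ and $x\in J$. For $0<\sigma<s\le1/2$ put

$$\Delta_\tau(y)=(s\rho-|y-\tau|)_+,\qquad\xi(\tau)=\mathbb P_n\Delta_\tau-\int\Delta_\tau f .$$

Suppose that $J$ is not spoiled and that $\tau$ is a knot with $|\tau-x|\le\sigma\rho$. Then $\Delta_\tau$ is supported in $3J$, where $\hat f_n\ge f-T\rho^2$. By (1),

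$$
\xi(\tau)\ge\int\Delta_\tau(\hat f_n-f)\ge-Ts^2\rho^4.\tag{14}
$$

On the other hand, $\xi(x)$ has variance at least $(1/3-o(1))s^3\rho^8$, and its independent summands are $O(\rho^6)$. By the Berry–Esseen theorem, $\xi(x)\le-s^{3/2}\rho^4/2$ with probability at least $0.15$ for large $n$, uniformly in $f$ and $x$. Moreover, $\xi$ is Lipschitz and $\mathbb E\,\xi'(\tau)^2\le2s\rho^6\le\rho^6$. Therefore

$$\mathbb E\sup_{|\tau-x|\le\sigma\rho}|\xi(\tau)-\xi(x)|\le2\sigma\rho^4 .$$

Choose $s$ with $Ts^{1/2}<1/4$, and put $\sigma=s^{3/2}/160$. By Markov's inequality, the supremum exceeds $s^{3/2}\rho^4/4$ with probability at most $0.05$. So, with probability at least $0.1$, inequality (14) fails for all $\tau$ within $\sigma\rho$ of $x$. On that event either $J$ is spoiled or there is no knot within $\sigma\rho$ of $x$.

Let $O_n$ be the set of points of $G$ at distance more than $\sigma\rho$ from all knots and from $\partial G$. Integrate the preceding statement over the tame intervals with respect to $\mu$, and then over the prior. With (12) and (13) this gives

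$$
\mathbb E\,\mu(O_n)\ge c_2|G|,\qquad c_2=c_1/40.\tag{15}
$$

**Step 3: rounding off the corners.** Mollify the indicator of the $(\sigma\rho/2)$-neighbourhood of $O_n$ at scale $\sigma\rho/4$. This gives a smooth function $w\ge0$ that is determined by the data. It equals 1 on $O_n$, vanishes near the knots and outside a compact subset of the interior of $G$, and satisfies $|w''|\le C\rho^{-2}$.

Let $\mathcal A$ be the event that $1/4\le\hat f_n\le2$ on $G$. By (2) and (F1), its probability tends to one. On $\mathcal A$, the measure $D^2\hat\psi_n$ is carried by the knots, so

$$
\int w''(\psi-\hat\psi_n)=\int w\,d\mu\ge\mu(O_n).\tag{16}
$$

On $G$ put

$$e=f^{1/2}-\hat f_n^{1/2},\qquad\phi=-2\rho^2w''f_0^{-1/2}\,1_{\mathcal A}.$$

Then $|\phi|\le C_2$. On $\mathcal A$ we have $\hat\psi_n-\psi=2ef_0^{-1/2}+O(e^2+\rho^2|e|)$. Since $\mathbb E\int_Ge^2=O(\rho^4)$, relations (15) and (16) yield

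$$\mathbb E\int_G\phi\,e\ge(c_2|G|-o(1))\rho^2 .$$

The function $\phi$ depends only on the data, on $f_0$ and on $G$. Hence $\check f=(\hat f_n^{1/2}+\theta\rho^2\phi)_+^2$ is an estimator. Expanding the square gives

$$\mathcal R(\check f)\le\mathcal R(\hat f_n)-2\theta c_2+\theta^2C_2^2+o(1).$$

The choice $\theta=c_2/C_2^2$ proves the claim with $c_3=c_2^2/C_2^2$. ∎

**Comments on the assumptions.** Some restriction on the dimension is needed for squared Hellinger loss. For $d\ge3$, estimation of the support alone costs at least the order $n^{-2/(d+1)}$ (Kim and Samworth, 2016), which is larger than $n^{-4/(d+4)}$. We do not treat the case $d=2$, where the two orders coincide. Our estimators are not required to integrate to one or to be log-concave, and the constants refer to this unrestricted minimax risk.
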